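\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title{The weak topology determines a Banach space up to isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two real Banach spaces are homeomorphic in their weak topologies if and only if they are linearly isomorphic. This solves Banakh's problem of classifying topologically the Banach spaces endowed with the weak topology. No separability or reflexivity is assumed, and a homeomorphism between nonempty weakly open subsets suffices. The main tool is a uniform boundedness principle for the filter of weak neighbourhoods: every weakly continuous map is locally bounded modulo finitely many linear operators.
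\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces are real, and \emph{operator} means bounded linear operator. We write $X_w$ for $X$ with its weak topology. A map is \emph{weakly continuous} if it is continuous for the weak topologies on both sides.

By the theorems of M.~I.~Kadets \cite{Kad67} and Toru\'nczyk \cite{Tor}, the norm topology of an infinite-dimensional Banach space remembers only the density character. Banakh posed the corresponding problem for the weak topology \cite[Problem~1]{Ban}:
\begin{quote}
\emph{Give topological classification of Banach spaces endowed with the weak topology.}
\end{quote}

\subsection*{Previous results}
Banakh solved a weaker problem. If $X^*$ and $Y^*$ are separable, then $X_w$ and $Y_w$ are \emph{sequentially} homeomorphic if and only if they have the same closed bounded subsets up to homeomorphism \cite[Theorem~1]{Ban}. In particular, all separable reflexive spaces of infinite dimension are sequentially homeomorphic in their weak topologies. Bargetz, K\k{a}kol and Sobota \cite[Section~4]{BKS} treated sequential homeomorphisms of Schur spaces, and gave examples of spaces with non-homeomorphic weak topologies.

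Various classes of spaces $X_w$ can be separated by general topological properties, such as $\sigma$-compactness, the Lindel\"of property or the existence of special networks \cite{Cor,GKKM,GKZ}. Marciszewski \cite{Mar} constructed a nonseparable $C(K)$ that is not weakly homeomorphic to its square. In 2026, Kania and K\k{a}kol \cite{KK} (for compact $T$) and Krupski and Marciszewski \cite{KM26} (for Tychonoff $T$) proved that an infinite-dimensional $X_w$ is never homeomorphic to a space $C_p(T)$.

To our knowledge, no two separable reflexive spaces of infinite dimension had been distinguished by their weak topologies. This includes $\ell_2$ and $\ell_3$.

\subsection*{New results}
We solve Banakh's problem in full.

\begin{mainthm}\label{A}
For Banach spaces $X$ and $Y$ the following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are linearly isomorphic.
\item $X_w$ and $Y_w$ are homeomorphic.
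\item Some nonempty open subset of $X_w$ is homeomorphic to an open subset of $Y_w$.
\end{enumerate}
\end{mainthm}

Thus $c_0$ and the spaces $\ell_p$, $1\le p\le\infty$, are pairwise non-homeomorphic in their weak topologies. A Banach space weakly homeomorphic to a Hilbert space is isomorphic to it. Even one extra dimension is detected: the separable reflexive space $X$ of Gowers and Maurey \cite{GM} is not isomorphic to its hyperplanes, so $X_w\times\R$ is not homeomorphic to $X_w$. We also show that $(\ell_p)_w$ does not embed topologically in $(\ell_q)_w$ for distinct $p,q\in(1,\infty)$ (Corollary~\ref{emb}).

Theorem~\ref{A} rests on a structure theorem for arbitrary weakly continuous maps.

\begin{mainthm}\label{B}
Let $\Omega\subset X$ be weakly open, let $h\colon\Omega\to Y$ be weakly continuous, and let $x_0\in\Omega$. There are a weak neighbourhood $U\subset\Omega$ of $x_0$, an integer $N$ and operators $A_1,\dots,A_N\colon X\to Y^{**}$ such that
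\begin{equation}\label{dom}
|g(h(x))|\le N\|g\|+\sum_{i=1}^N|\langle A_ix,g\rangle|\qquad(x\in U,\ g\in Y^*).
\end{equation}
Consequently, there are functions $\psi_i\colon U\to[-1,1]$ with
\begin{equation}\label{rep}
\Big\|h(x)-\sum_{i=1}^N\psi_i(x)A_ix\Big\|\le N\qquad(x\in U).
\end{equation}
\end{mainthm}

\subsection*{The method and its sources}
One motivation is the idea behind the paper of V.~Kadets and Manskova \cite{KaMa} on filter bases; see also \cite{Kad04}. The Banach--Steinhaus theorem fails for convergence along a filter. But such convergence is still a statement about the planks $\Pi(\xi)=\{g:|\langle\xi,g\rangle|\le1\}$ covering the space of test vectors, and this constrains norms. Using Ball's plank theorem \cite{Ball}, they show that $\sum\|\xi_n\|^{-1}=\infty$ whenever $0$ is a weak$^*$ cluster point of $(\xi_n)$ \cite[Theorem~2.5]{KaMa}.

This already restricts the growth of nonlinear maps. For example, $0$ is a weak cluster point of $(\sqrt n\,e_n)$ in $\ell_2$. Hence a weakly continuous $h\colon\ell_2\to Y$ with $h(0)=0$ must satisfy $\sum\|h(\sqrt n\,e_n)\|^{-1}=\infty$. Weakly convergent sequences are bounded and do not see such restrictions.

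We consider the whole filter of weak neighbourhoods of a point. Inequality \eqref{dom} is an analogous substitute for uniform boundedness. It gives the inclusion of planks
\[
B_{Y^*}\cap\Pi(A_1x)\cap\dots\cap\Pi(A_Nx)\subset 2N\,\Pi(h(x))\qquad(x\in U).
\]
The proof of \eqref{dom} uses Baire's theorem.

The main new step is Proposition~\ref{lin}: the functionals that control $g\circ h$ can be chosen to depend \emph{linearly} on $g$. Its first two steps adapt the closed relations and $\Delta$-system arguments of Okunev \cite{Ok} and Krupski--Marciszewski \cite{KM17}. Section~\ref{sB} deduces Theorem~\ref{B}. Section~\ref{sF} extracts a Fredholm operator from a homeomorphism. Section~\ref{sI} shows that its index is zero, by a fixed point argument related to the Gorelik principle \cite{Gor,JLS}.

\section{Supports of weakly continuous functions}

For a linear subspace $D\subset X^*$, not necessarily closed, let $\sigma(X,D)$ be the topology generated by $D$, and let $D_\perp=\bigcap_{f\in D}\ker f$. We use three elementary facts.
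\begin{itemize}
\item Every linear functional on a finite-dimensional subspace of $X^*$ is evaluation at a point of $X$.
\item Every weak neighbourhood of $z$ contains $z+L+\delta B_X$ for some $\delta>0$ and some closed subspace $L$ of finite codimension.
\item A finite-rank operator is bounded on a weak neighbourhood of any given point.
\end{itemize}

\begin{lemma}\label{supp}
Let $\varphi\colon X\to\R$ be weakly continuous.
\begin{enumerate}
\item[(a)] If $\varphi$ is $\sigma(X,D)$-continuous at every point of a norm-dense set $Q$, then it is $\sigma(X,D)$-continuous everywhere.
\item[(b)] There is a least subspace $D\subset X^*$ for which $\varphi$ is $\sigma(X,D)$-continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in X$ and $\eps>0$. Call a finite-dimensional subspace $F\subset X^*$ \emph{sufficient} if $|\varphi-\varphi(x)|\le\eps$ on some $\sigma(X,F)$-open set $V\ni x$. Sufficient subspaces exist. We claim that if $F$ is sufficient and $D$ is as in (a), then $F\cap D$ is sufficient.

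The set $V'=V+(F\cap D)_\perp$ is norm-open and invariant under translation by $(F\cap D)_\perp$, so it is $\sigma(X,F\cap D)$-open. Let $q\in Q\cap V'$, and choose $v\in V$ that agrees with $q$ on $F\cap D$. For each finite-dimensional $D'\subset D$, evaluation at $q$ on $D'$ and evaluation at $v$ on $F$ agree on $D'\cap F$. Hence some $z_{D'}\in X$ agrees with $q$ on $D'$ and with $v$ on $F$. Then $z_{D'}\in V$, and $z_{D'}\to q$ in $\sigma(X,D)$ as $D'$ increases. Therefore $|\varphi(q)-\varphi(x)|\le\eps$. By density the same inequality holds throughout $V'$. This proves the claim, and (a) follows.

By the claim, a sufficient subspace of least dimension is contained in every $D$ for which $\varphi$ is $\sigma(X,D)$-continuous. As $x$ and $\eps$ were arbitrary, the intersection of all these $D$ satisfies (b).
\end{proof}

We denote the subspace in (b) by $\supp\varphi$. By minimality,
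\begin{equation}\label{sub}
\supp(\varphi_1\pm\varphi_2)\subset\supp\varphi_1+\supp\varphi_2 .
\end{equation}

\section{Supports depend linearly on the functional}

In this section $X$ and $G$ are separable Banach spaces. \emph{Countable-dimensional} means of at most countable algebraic dimension. Spans and sums of subspaces are algebraic. A property holds for \emph{generic} points of $G^m$ if it holds on a norm-comeagre set. We write $O(a,r)$ for an open ball in $G$.

\begin{proposition}\label{lin}
Let $h\colon X\to G^*$ be such that $\varphi_g(x)=\langle h(x),g\rangle$ is weakly continuous in $x$ for every $g\in G$. Then there are a countable-dimensional subspace $D_0\subset X^*$ and operators $T_1,T_2,\ldots\colon G\to X^*$ such that
\[
\supp\varphi_g\subset D_0+\spn\{T_ig:i\in\N\}\qquad\text{for generic }g\in G.
\]
\end{proposition}

We use the following standard results for Polish spaces $P_1,P_2$ and a Borel set $\Gamma\subset P_1\times P_2$.
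\begin{itemize}
\item \emph{Kuratowski--Ulam} \cite[8.41]{Kec}. The set $\Gamma$ is comeagre if and only if comeagre many of its vertical sections are comeagre.
\item \emph{Arsenin--Kunugui} \cite[18.18]{Kec}. If all vertical sections of $\Gamma$ are $\sigma$-compact, then its projection to $P_1$ is Borel, and $\Gamma$ contains the graph of a Borel function defined on that projection.
\end{itemize}
Recall also that a nonmeagre Borel set is comeagre in some nonempty open set. Homeomorphisms such as $(a,b)\mapsto(a,a+b)$ preserve genericity.

Evaluation at a dense sequence of $X$ identifies $X^*$ with a $\sigma$-compact subset of $\R^{\N}$. On bounded sets this gives the weak$^*$ topology. We use the resulting Borel structure on $X^*$. The norm, the linear operations and adjoint operators are Borel.

A countable-dimensional subspace $C\subset X^*$ is $\sigma$-compact. So is the set of $n$-tuples that are linearly dependent modulo $C$, because it is a projection of
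\[
\Big\{(u,\lambda,d)\in(X^*)^n\times S^{n-1}\times C:\ \sum_i\lambda_iu_i=d\Big\}.
\]
Hence the rank $\rk_C(u_1,\dots,u_n)$ of a tuple in $X^*/C$ is a Borel function of the tuple.

We first prove a variant of the classical results on almost additive maps.

\begin{lemma}\label{lift}
Let $D_0\subset X^*$ be countable-dimensional and let $s\colon G\to X^*$ be Borel. Suppose that
\begin{equation}\label{add}
s(a+b)-s(a)-s(b)\in D_0\qquad\text{for generic }(a,b)\in G^2.
\end{equation}
Then there is an operator $T\colon G\to X^*$ with $s(t)-Tt\in D_0$ for generic $t\in G$.
\end{lemma}

\begin{proof}
Write $D_0$ as an increasing union of finite-dimensional spaces. For one of them, $C$, we have $s(a+b)-s(a)-s(b)\in C$ generically on some product $O(a_0,3r)\times O(b_0,3r)$. Let $P$ be a bounded projection of $X$ onto $C_\perp$, and put $u=P^*\circ s$. Then $P^*$ vanishes on $C$, and $u-s$ takes values in $C$. In particular $u(a+b)=u(a)+u(b)$ generically on that product.

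Fix any $t$ with $\|t\|<r$. For generic $(a,b)\in O(a_0,r)\times O(b_0,r)$,
\[
u(a+t)+u(b)=u(a+t+b)=u(a)+u(b+t).
\]
Fixing a suitable $b$ by Kuratowski--Ulam, we find a vector $\ell(t)\in X^*$, necessarily unique, with
\begin{equation}\label{ell}
u(a+t)-u(a)=\ell(t)\qquad\text{for generic }a\in O(a_0,r).
\end{equation}
Taking a generic $a\in O(a_0,r/2)$ shows that $\ell(t+t')=\ell(t)+\ell(t')$ whenever $\|t\|,\|t'\|<r/2$.

There are a constant $M$ and a ball $O(a_1,2r_1)\subset O(a_0,r)$ on which $\|u\|\le M$ generically. By \eqref{ell}, $\|\ell(t)\|\le2M$ for all small $t$. Thus $Tt=\lim_j2^j\ell(2^{-j}t)$ is an additive extension of $\ell$ that is bounded near $0$. So $T$ is an operator.

Comparing \eqref{add} with \eqref{ell} and using Kuratowski--Ulam, we get $s(t)-Tt\in D_0$ for generic $t\in O(0,r)$. Suppose this holds generically on $O(0,\rho)$. For generic $t\in O(0,2\rho)$, and generic $a$ in the nonempty open set $O(0,\rho)\cap O(t,\rho)$, we have
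\[
s(t)\equiv s(a)+s(t-a)\equiv Ta+T(t-a)=Tt\pmod{D_0}.
\]
So it holds generically on $O(0,2\rho)$. Iterating proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}]
\emph{Step 1: a Borel upper bound for the supports.}
Fix a countable dense set $Q\subset X$. For $q\in Q$ and $m,N\in\N$, let $\Gamma_{q,m,N}$ consist of all $(g,u_1,\dots,u_N)\in G\times(NB_{X^*})^N$ such that, for every $x\in X$,
\[
\max_{i\le N}|u_i(x-q)|<1\ \Longrightarrow\ |\varphi_g(x)-\varphi_g(q)|\le1/m.
\]
For fixed $x$, failure of this implication is an open condition for the norm topology on $G$ and the weak$^*$ topology on $NB_{X^*}$. So $\Gamma_{q,m,N}$ is closed and has compact sections. Select $u_1,\dots,u_N$ as Borel functions of $g$ on its projection, and extend them by zero. Enumerate the functions obtained for all $q,m,N$ as $f_1,f_2,\ldots\colon G\to X^*$.

For all $g,q,m$, weak continuity puts $g$ in the projection of some $\Gamma_{q,m,N}$. Lemma~\ref{supp}(a) therefore gives
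\[
\supp\varphi_g\subset\spn\{f_n(g):n\in\N\}\qquad(g\in G).
\]

\emph{Step 2: removing a common root.}
Put $r_n^C(g)=\rk_C(f_1(g),\dots,f_n(g))$. Fix a countable base of nonempty open sets of $G$. For each basic set $O$ and all integers $n\ge1$, $k\ge0$, choose, if there is one, a countable-dimensional $C$ such that $r_n^C\le k$ generically on $O$. Let $D_0$ be the sum of the chosen spaces. It is countable-dimensional. Put
\[
D(g)=D_0+\spn\{f_n(g):n\in\N\}.
\]
We claim that for every countable-dimensional $D\supset D_0$,
\begin{equation}\label{root}
D(g)\cap D=D_0\qquad\text{for generic }g.
\end{equation}
Suppose that a Borel set $\{g:r_n^D(g)\le k<r_n^{D_0}(g)\}$ is nonmeagre. Then it is comeagre in some basic $O$. So a space $C\subset D_0$ was chosen for $(O,n,k)$, and $r_n^{D_0}\le r_n^C\le k$ generically on $O$. This is a contradiction. Thus, for generic $g$, we have $r_n^D(g)=r_n^{D_0}(g)$ for all $n$. This says that the natural map $D(g)/D_0\to X^*/D$ is injective, which is \eqref{root}.

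In the vector space $X^*/D_0$ define
\[
S(g)=(D_0+\supp\varphi_g)/D_0\ \subset\ W(g)=D(g)/D_0 .
\]
Since $\varphi_g$ is linear in $g$, \eqref{sub} gives
\begin{equation}\label{S}
S(a\pm b)\subset S(a)+S(b)\qquad(a,b\in G).
\end{equation}
We make no measurability claim about $S$.

The condition that the sum $W(g_1)+\dots+W(g_m)$ is direct is Borel. Indeed, it says that for each $n$ the rank of $(f_i(g_j))_{i\le n,\,j\le m}$ modulo $D_0$ equals $\sum_jr_n^{D_0}(g_j)$. By \eqref{root}, Kuratowski--Ulam and induction on $m$, this condition holds for generic $(g_1,\dots,g_m)$. Using $m=2$ and $m=3$, we can fix $c\in G$ such that
\begin{enumerate}
\item[(i)] the set $H=\{a\in G:W(a)\cap W(c+a)=0\}$ is comeagre;
\item[(ii)] the sum $W(c)+W(a)+W(b)$ is direct for generic $(a,b)$.
\end{enumerate}

\emph{Step 3: additive coordinates.}
Let $e\in S(c)$ and $a\in G$. Since $S(c)\subset S(c+a)+S(a)$, there is $w$ with
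\begin{equation}\label{wS}
w\in S(a),\qquad e+w\in S(c+a).
\end{equation}
If $a\in H$, then even the weaker conditions
\begin{equation}\label{wW}
w\in W(a),\qquad e+w\in W(c+a)
\end{equation}
have only one solution. Call it $\theta_e(a)$. It satisfies \eqref{wS}, and by uniqueness it is linear in $e$. Since $S(a)\subset S(c+a)+S(c)$, every $w\in S(a)$ satisfies \eqref{wS} for some $e\in S(c)$. Hence
\begin{equation}\label{onto}
S(a)=\{\theta_e(a):e\in S(c)\}\qquad(a\in H).
\end{equation}

We claim that
\begin{equation}\label{thadd}
\theta_e(a+b)=\theta_e(a)+\theta_e(b)\qquad\text{for generic }(a,b).
\end{equation}
Take $(a,b)$ such that $a,b,a+b\in H$ and the sum in (ii) is direct. By \eqref{S}, $\theta_e(a+b)=\alpha+\beta$ with $\alpha\in S(a)$ and $\beta\in S(b)$. Also
\[
e+\alpha+\beta\in S(c+a+b)\subset S(c+a)+S(b).
\]
So $e+\alpha+\beta=v+\beta'$, where $v\in S(c+a)\subset S(c)+S(a)$ and $\beta'\in S(b)$. Then
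\[
e+\alpha-v=\beta'-\beta\in\big(W(c)+W(a)\big)\cap W(b)=0 .
\]
Thus $e+\alpha\in S(c+a)$, which means $\alpha=\theta_e(a)$. By symmetry $\beta=\theta_e(b)$. This proves \eqref{thadd}.

\emph{Step 4: lifting to operators.}
Let $(e_i)$ be a sequence spanning $S(c)$, with representatives $\tilde e_i\in X^*$. For each $i$, consider
\[
\{(a,u)\in G\times X^*:\ u\in D(a),\ \tilde e_i+u\in D(c+a)\}.
\]
This set is Borel, because $u\in D(a)$ means that $\rk_{D_0}(f_1(a),\dots,f_n(a),u)=r_n^{D_0}(a)$ for some $n$. Its sections are nonempty by \eqref{wS}. They are countable-dimensional affine spaces, hence $\sigma$-compact. Let $s_i\colon G\to X^*$ be a Borel selection.

By uniqueness in \eqref{wW}, $s_i(a)+D_0=\theta_{e_i}(a)$ for $a\in H$. By \eqref{thadd} and Lemma~\ref{lift}, there is an operator $T_i\colon G\to X^*$ with $T_ia+D_0=\theta_{e_i}(a)$ for generic $a$. Now \eqref{onto} completes the proof.
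\end{proof}

The following consequence is not needed later.

\begin{corollary}\label{emb}
Let $Y\neq0$ be separable and reflexive, and let $X$ be a Banach space. If $X_w$ is homeomorphic to a subset of $Y_w$, then $X$ is isomorphic to a subspace of $Y^n$ for some $n$.
\end{corollary}

\begin{proof}
Every subset of $Y_w$ is separable, so $X$ is separable. Apply Proposition~\ref{lin} to the embedding, with $G=Y^*$, and let $(d_i)$ span $D_0$. Every $g\in G$ is a sum of two elements of any given comeagre set. So all $\varphi_g$ are $\sigma(X,D)$-continuous for $D=D_0+\sum_iT_i(G)$. The $\varphi_g$ generate the weak topology of $X$, whence $D=X^*$.

By Baire's theorem, for some $k$ the operator $\R^k\times G^k\to X^*$ given by $(\lambda,g)\mapsto\sum_{i\le k}(\lambda_id_i+T_ig_i)$ has nonmeagre range. By the open mapping theorem it is onto. Its adjoint embeds $X$ in $\R^k\times Y^k$, which embeds in $Y^{2k}$.
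\end{proof}

\section{Proof of Theorem \ref{B}}\label{sB}

Translations change \eqref{dom} only by a multiple of $\|g\|$, and $N$ can be increased by adding zero operators. So assume $x_0=0$ and $h(0)=0$.

We may also assume $\Omega=X$. Indeed, $\Omega$ contains $\{\nu<3\}$, where $\nu$ is the maximum of the absolute values of finitely many functionals. Multiply $h$ by a continuous function of $\nu$ that equals $1$ for $\nu\le1$ and $0$ for $\nu\ge2$, and extend by zero.

Consider pairs $(X_0,G)$ of closed separable subspaces $X_0\subset X$ and $G\subset Y^*$. Call such a pair \emph{$N$-good} if there are $f_1,\dots,f_N\in X_0^*$ and bilinear forms $\beta_1,\dots,\beta_N$ on $X_0\times G$, all of norm at most $N$, such that
\begin{equation}\label{good}
|g(h(x))|\le N\|g\|+\sum_{i=1}^N|\beta_i(x,g)|
\end{equation}
for all $g\in G$ and all $x\in X_0$ with $\max_i|f_i(x)|<1$.

\emph{Step 1: every pair is $N$-good for some $N$.}
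Apply Proposition~\ref{lin} to the map $X_0\to G^*$, $x\mapsto h(x)|_G$. Let $(d_i)$ span $D_0$. Let $G_k$ be the set of $g\in G$ such that, for every $x\in X_0$,
\[
\max_{i\le k}|d_i(x)|<\tfrac1k\ \text{ and }\ \max_{i\le k}|(T_ig)(x)|<\tfrac1k\quad\Longrightarrow\quad|g(h(x))|\le1 .
\]
Each $G_k$ is closed, and $\bigcup_kG_k$ is comeagre by the proposition. So some $G_k$ contains a ball $O(g_0,\rho)$.

Suppose that $|d_i(x)|<1/k$ and $|(T_ig_0)(x)|<1/(2k)$ for $i\le k$. These conditions define a weak neighbourhood of $0$ in $X_0$. If $\|g\|<\rho$ and $\max_{i\le k}|(T_ig)(x)|<1/(2k)$, then both $g_0$ and $g_0+g$ lie in the plank $\Pi(h(x))$. Hence $|g(h(x))|\le2$. By homogeneity,
\[
|g(h(x))|\le\frac2\rho\|g\|+4k\sum_{i\le k}|(T_ig)(x)|\qquad(g\in G).
\]
So the pair is $N$-good for large $N$.

\emph{Step 2: passing to the whole spaces.}
An $N$-good pair is $(N+1)$-good, and every smaller pair is $N$-good. Any countably many pairs are contained in a single pair. It follows that one $N$ works for all pairs.

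Choose $f_i,\beta_i$ for each pair, and extend them by zero as functions on $X$ and $X\times Y^*$. Take pointwise limits along an ultrafilter containing all tails of the directed set of pairs. The limits are functionals $f_i\in X^*$ and bilinear forms $\beta_i$ on $X\times Y^*$, of norm at most $N$.

Fix $x\in X$ and $g\in Y^*$. If the limit functionals satisfy $\max_i|f_i(x)|<1$, then \eqref{good} holds at $(x,g)$ for a set of pairs in the ultrafilter. So it holds for the limit forms. Defining $\langle A_ix,g\rangle=\beta_i(x,g)$ gives \eqref{dom}.

\emph{Step 3: the representation.}
Fix $x\in U$, and give $Y^*\times\R^N$ the norm $N\|g\|+\sum|t_i|$. By \eqref{dom}, the functional
\[
\big(g,(\langle A_ix,g\rangle)_{i\le N}\big)\longmapsto g(h(x))
\]
has norm at most $1$ on its domain. A Hahn--Banach extension has the form $(g,t)\mapsto\langle b,g\rangle+\sum\psi_it_i$, with $b\in Y^{**}$, $\|b\|\le N$ and $|\psi_i|\le1$. Thus $h(x)=b+\sum\psi_iA_ix$, which is \eqref{rep}. \qed

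\section{From a homeomorphism to a Fredholm operator}\label{sF}

The coefficients in \eqref{rep} are not asserted to be continuous. We show that, modulo finite-rank operators, the combination $\sum\psi_i(x)A_i$ is almost constant on suitable weakly open sets.

For a finite-dimensional space $\cA$ of operators from $X$ to a Banach space $Z$, let $\cA_0$ be its subspace of finite-rank operators. The next lemma is a standard fact on locally linearly dependent operators; compare \cite{BS}.

\begin{lemma}\label{sep}
Every closed subspace $L\subset X$ of finite codimension contains a vector $v$ such that $\{A\in\cA:Av=0\}=\cA_0$.
\end{lemma}

\begin{proof}
Shrink $L$ so that all members of $\cA_0$ vanish on it. Choose $v\in L$ maximizing $\dim\cA v$, and let $A_1v,\dots,A_mv$ be a basis of $\cA v$. Let $A\in\cA$ satisfy $Av=0$. Suppose that $Aw\notin\cA v$ for some $w\in L$. Then, for small $t\ne0$, the vectors
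\[
A_1(v+tw),\ \dots,\ A_m(v+tw),\ t^{-1}A(v+tw)=Aw
\]
are linearly independent. This contradicts maximality. So $A(L)\subset\cA v$, and $A$ has finite rank.
\end{proof}

\begin{lemma}\label{freeze}
Let $U\subset X$ be nonempty and weakly open, and let $k\colon U\to Z$ be weakly continuous. Let $x\mapsto A(x)$ be a bounded function from $U$ to $\cA$ such that
\[
\sup_{x\in U}\|k(x)-A(x)x\|<\infty .
\]
For every $\eps>0$ there are a nonempty weakly open $U'\subset U$ and $A'\in\cA$ with
\[
\dist(A(x)-A',\cA_0)\le\eps\qquad(x\in U').
\]
If $k=0$, one can take $A'=0$.
\end{lemma}

\begin{proof}
Choose $z$ and a closed finite-codimensional $L$ with $z+L\subset U$. Take $v\in L$ from Lemma~\ref{sep}. Let $A_1,\dots,A_m$ be a basis of a complement of $\cA_0$ in $\cA$. The vectors $A_iv$ are independent, so there are $\lambda_j\in Z^*$ with $\lambda_j(A_iv)=\delta_{ij}$. Put $\psi_j(x)=\lambda_j(A(x)v)$. Then $A(x)-\sum_j\psi_j(x)A_j\in\cA_0$.

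For $t>0$, let $U_t$ be the set of $x\in U$ such that
\[
|\lambda_j(k(x)-k(z+tv))|<1,\qquad|\lambda_j(R(x-z-tv))|<1
\]
for all $j$ and all $R$ in a fixed basis of $\cA$. This set is weakly open and contains $z+tv$. For $x\in U_t$,
\[
\lambda_j(k(z+tv))=\lambda_j(A(x)x)+O(1)=\lambda_j(A(x)(z+tv))+O(1)=t\psi_j(x)+O(1),
\]
with error bounds independent of $x$ and $t$. For large $t$, take $U'=U_t$ and
\[
A'=t^{-1}\sum_j\lambda_j(k(z+tv))A_j. \qedhere
\]
\end{proof}

From now on, $h\colon\Omega\to\Omega'$ is a homeomorphism between nonempty open subsets of $X_w$ and $Y_w$.

\begin{proposition}\label{fred}
There are operators $A\colon X\to Y$ and $B\colon Y\to X$ with the following property. For every $\eps>0$ there are a nonempty weakly open $U\subset\Omega$ and $M<\infty$ such that
\begin{equation}\label{approx}
\|h(x)-Ax\|\le\eps\|x\|+M,\qquad\|x-Bh(x)\|\le\eps\|h(x)\|+M\qquad(x\in U).
\end{equation}
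These operators are Fredholm, and $\ind A+\ind B=0$.
\end{proposition}

The approximation property in the proposition is unaffected by equivalent renormings. It is also unaffected by finite-rank perturbations of $A$ and $B$, since we may shrink $U$ and increase $M$.

\begin{proof}
Apply Theorem~\ref{B} to $h$ at a point $x_0$ and to $h^{-1}$ at $h(x_0)$. We get a nonempty weakly open $U_0\subset\Omega$ with
\[
\sup_{x\in U_0}\|h(x)-A(x)x\|<\infty,\qquad\sup_{y\in h(U_0)}\|h^{-1}(y)-B(y)y\|<\infty .
\]
Here $A(\cdot)$ and $B(\cdot)$ are bounded functions with values in finite-dimensional spaces $\cA$ and $\mathcal B$ of operators $X\to Y^{**}$ and $Y\to X^{**}$. Split off $\cA_0$ and $\mathcal B_0$ as direct summands. After shrinking $U_0$, their contributions to $A(x)x$ and $B(y)y$ are bounded. So we may assume $\cA_0=0$ and $\mathcal B_0=0$.

Let $\kappa\colon Y^{**}\to Y^{**}/Y$ be the quotient map. Then $\kappa A(x)x$ is bounded on $U_0$. So Lemma~\ref{freeze} applies, on any nonempty weakly open subset of $U_0$, both to $k=h$ with $A(\cdot)$ and to $k=0$ with $\kappa A(\cdot)$. The same holds for $h^{-1}$.

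Since $h$ is a homeomorphism, we can make these four applications one after another, and repeat. We obtain nonempty weakly open sets $U_0\supset U_1\supset U_2\supset\cdots$ such that, for $n\ge1$,
\[
\|A(x)-A(x')\|\le\tfrac1n,\qquad\dist\big(\kappa A(x),(\kappa\cA)_0\big)\le\tfrac1n\qquad(x,x'\in U_n),
\]
and the analogous statements hold for $B(\cdot)$ on $h(U_n)$.

Hence there is $\tilde A\in\cA$ with $\|A(x)-\tilde A\|\le1/n$ on $U_n$ for all $n$. The space $(\kappa\cA)_0$ is finite-dimensional, hence closed, so $\kappa\tilde A$ has finite rank. Let $P$ be a bounded projection of $X$ onto $\ker\kappa\tilde A$. Then $A=\tilde AP$ takes values in $Y$ and is a finite-rank perturbation of $\tilde A$. Construct $\tilde B$ and $B$ in the same way. The operators $\tilde A,\tilde B$ satisfy \eqref{approx} on $U_n$ with $\eps=1/n$. So $A,B$ satisfy it on a smaller open set.

For $x\in U$, \eqref{approx} gives
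\[
\|x-BAx\|\le\|x-Bh(x)\|+\|B\|\,\|h(x)-Ax\|\le\eta\|x\|+M',
\]
where $\eta=\eps(\|A\|+\|B\|+\eps)$ and $M'$ is a constant. Choose $z+L\subset U$ with $L$ closed and of finite codimension. Putting $x=z+tv$ with $v\in L$ and letting $t\to\infty$, we get $\|(I-BA)|_L\|\le\eta$.

Thus the bounded set $(I-BA)^*(B_{X^*})$ lies within distance $\eta$ of the finite-dimensional space $L^\perp$. Since $\eta$ can be made arbitrarily small, this set is totally bounded. By Schauder's theorem $I-BA$ is compact. By symmetry $I-AB$ is compact. So $A$ and $B$ are Fredholm, and $\ind A+\ind B=\ind BA=0$.
\end{proof}

\section{The index is zero}\label{sI}

Balls need not be weakly compact, so we use approximate fixed points. The following lemma is well known; see \cite{BKL} for background.

\begin{lemma}\label{afp}
Let $K$ be a nonempty bounded convex subset of a Banach space, and let $\Psi\colon K\to K$ be weakly continuous. There is a net $(\xi_\alpha)$ in $K$ with $\xi_\alpha-\Psi(\xi_\alpha)\to0$ weakly.
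\end{lemma}

\begin{proof}
Let $\nu$ be the maximum of the absolute values of finitely many functionals. It suffices to find $\xi\in K$ with $\nu(\xi-\Psi(\xi))<1$. Choose $k_1,\dots,k_n\in K$ such that every point of $K$ has $\nu$-distance less than $1$ from some $k_j$. Put
\[
J(\xi)=\frac{\sum_j(1-\nu(\xi-k_j))_+\,k_j}{\sum_j(1-\nu(\xi-k_j))_+}\qquad(\xi\in K).
\]
Then $\nu(J(\xi)-\xi)<1$, and $J\circ\Psi$ is a continuous self-map of the convex hull of the $k_j$. Brouwer's theorem gives a fixed point, which is the required $\xi$.
\end{proof}

\begin{proposition}\label{index}
The operator $A$ of Proposition~\ref{fred} satisfies $\ind A\le0$.
\end{proposition}

\begin{proof}
Suppose that $m=\ind A>0$. After a finite-rank perturbation, $A$ is onto and has an $m$-dimensional kernel. So we may assume that $X=Y\oplus\R^m$, with norm $\|y\|+|t|$, and that $A(y,t)=y$.

Take $U$ and $M$ from \eqref{approx} with $\eps=1/4$. After a translation in $X$ and a change of $M$, we have $0\in U$. Since $Y_w$ is regular, we may shrink $U$ around $0$ so that the weak closure $F$ of $h(U)$ lies in $\Omega'$.

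\emph{Coordinates.}
There are $\delta>0$ and a closed finite-codimensional $L\subset Y$, with quotient map $\pi\colon Y\to E=Y/L$, such that
\[
\{(y,t):\|\pi y\|+|t|\le\delta\}\subset U .
\]
Define $p\colon X\to E\oplus\R^m$ by $p(y,t)=(\pi y,t)$. Let $\Delta$ be the closed ball of radius $\delta$ about $0$ in $E\oplus\R^m$, for the sum norm.

There is a norm-continuous map $\gamma\colon E\to Y$ with
\[
\pi\gamma(u)=u,\qquad\|\gamma(u)\|\le\|u\|+1\qquad(u\in E).
\]
Indeed, near each point of $E$ a suitable affine right inverse of $\pi$ satisfies this bound. Both conditions are convex, so a partition of unity patches these local maps together.

For $w=(u,t)\in\Delta$ and $z\in L$, put
\[
x(w,z)=(\gamma(u)+z,\,t),\qquad\rho(w,z)=h(x(w,z))-z,\qquad v(w,z)=\pi\rho(w,z).
\]
Then $p(x(w,z))=w$, so $x(w,z)\in U$. All three maps are weakly continuous. By \eqref{approx}, there is $M_1\ge0$ with
\begin{equation}\label{rho}
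\|\rho(w,z)\|\le\tfrac14\|z\|+M_1\qquad(w\in\Delta,\ z\in L).
\end{equation}

\emph{Using the extra dimensions.}
The map $\Theta=p\circ h^{-1}\circ\gamma$ is continuous on the closed set $\gamma^{-1}(F)\subset E$. Extend it by Tietze's theorem to a continuous map $\Theta\colon E\to E\oplus\R^m$. Approximate $\Theta$ uniformly within $\delta/3$ by a smooth map. Since $m>0$, the image of this smooth map has measure zero. Subtracting a small vector outside that image, we get a continuous map $\Theta'\colon E\to E\oplus\R^m$ with
\begin{equation}\label{theta}
\Theta'(v)\ne0,\qquad\|\Theta'(v)-\Theta(v)\|<\delta\qquad(v\in E).
\end{equation}

\emph{The fixed point argument.}
Let $R=4M_1+2$ and $K=\Delta\times RB_L$. Writing $v=v(w,z)$ and $\rho=\rho(w,z)$, define
\[
\Psi(w,z)=\Big(-\delta\,\frac{\Theta'(v)}{\|\Theta'(v)\|},\ \gamma(v)-\rho\Big)\qquad((w,z)\in K).
\]
The second component lies in $L$, because $\pi\gamma(v)=v=\pi\rho$. By \eqref{rho}, its norm is at most
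\[
2\|\rho\|+1\le R/2+2M_1+1=R.
\]
So $\Psi$ is a weakly continuous self-map of $K$.

Let $(w_\alpha,z_\alpha)$ be a net given by Lemma~\ref{afp}. Put $x_\alpha=x(w_\alpha,z_\alpha)$ and $v_\alpha=v(w_\alpha,z_\alpha)$. By \eqref{rho}, the net $(v_\alpha)$ is bounded in the finite-dimensional space $E$. Passing to a subnet, assume $v_\alpha\to v_*$. The two components of the relation $(w_\alpha,z_\alpha)-\Psi(w_\alpha,z_\alpha)\to0$ give
\[
w_\alpha\to-\delta\,\frac{\Theta'(v_*)}{\|\Theta'(v_*)\|},\qquad h(x_\alpha)-\gamma(v_\alpha)\to0\ \text{ weakly}.
\]
Thus $h(x_\alpha)\to\gamma(v_*)$ weakly, and $\gamma(v_*)\in F\subset\Omega'$. Since $h^{-1}$ is weakly continuous,
\[
w_\alpha=p(x_\alpha)\to p\big(h^{-1}(\gamma(v_*))\big)=\Theta(v_*).
\]
Comparing the two limits of $(w_\alpha)$, we obtain
\[
\|\Theta'(v_*)-\Theta(v_*)\|=\|\Theta'(v_*)\|+\delta>\delta .
\]
This contradicts \eqref{theta}.
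\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. Assume (3), and take $A$ and $B$ from Proposition~\ref{fred}. Proposition~\ref{index} gives $\ind A\le0$. Condition \eqref{approx} is symmetric in $(h,A)$ and $(h^{-1},B)$, so the same argument gives $\ind B\le0$. The two indices sum to zero, so $\ind A=0$. A Fredholm operator of index zero has an invertible finite-rank perturbation. Hence $X$ and $Y$ are linearly isomorphic.
\end{proof}

\end{document}
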